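\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bz}{\mathbf z}
\newcommand{\bY}{\mathbf Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Topological entropy of noiseless neural networks with i.i.d.\ Gaussian couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the map $x\mapsto g\tanh(Wx)$, where $W$ is an $N\times N$ matrix with i.i.d.\ Gaussian entries of variance $1/N$, drawn once and then frozen. Mean-field theory predicts that this network is chaotic as soon as $g>1$. We show that, for every $g>1$, its topological entropy is positive with high probability and tends to infinity with $N$. The entropy is carried by orbits which obey the mean-field statistics at all times and along which tangent vectors grow at the predicted rate. The main step adapts a method devised to locate the outliers of non-Hermitian polynomials in random matrices.
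\end{abstract}

\section{Introduction}
\subsection{Previous results}
Sompolinsky, Crisanti and Sommers \cite{SCS} predicted in 1988 that a large network of sigmoidal units with independent random couplings is chaotic when its gain $g$ exceeds $1$. The discrete-time version of their model, studied in \cite{MSS,CDQS}, is the iteration of
$$f(x)=\phi(Wx),\qquad \phi=g\tanh,$$
where $\phi$ acts coordinatewise and $W$ has i.i.d.\ centered Gaussian entries of variance $1/N$. Let $\xi$ be a standard Gaussian variable. For $g>1$, the equation $q=\E\phi(\sqrt q\xi)^2$ has a unique positive solution. Set
$$d=\E\phi'(\sqrt q\xi),\qquad \chi=\E\phi'(\sqrt q\xi)^2,\qquad \lambda=\tfrac12\log\chi .$$
We check in Section \ref{lin} that $d<1<\chi$. The prediction is that the coordinates of $Wf^t(x)$ are distributed according to $\mathcal N(0,q)$ and that nearby orbits separate at rate $\lambda$. Numerical Lyapunov spectra and entropy rates can be found in \cite{EWA}, and mean-field derivations of the whole spectrum were recently given in \cite{Clark,WD}.

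The rigorous mean-field theory lets $N$ go to infinity on a bounded time interval, most often in the presence of noise; see \cite{BG,MS,CT}, and \cite{Tou} for recent work. The mean number of equilibria of the continuous-time model is studied in \cite{WT}. Chaos, on the other hand, concerns infinite times at fixed $N$. An orbit then explores all of $W$, and nothing guarantees a priori that the mean-field behaviour is more than a transient. To our knowledge, the following question has remained open for every value of $g$:
\begin{center}
\emph{for typical $W$, does $f$ have positive topological entropy?}
\end{center}

Our answer comes from the theory of outliers. Following \cite{Tao,BC}, Belinschi, Bordenave, Capitaine and C\'ebron \cite{BBCC} showed that, under a conditioning assumption, the outliers of a polynomial in i.i.d.\ and deterministic matrices are governed by its deterministic part. They linearize the model, separate a perturbation of bounded rank, and expand in a Neumann series. The series converges geometrically because a spectral radius is smaller than $1$, even if the norm is not, and each of its terms vanishes when tested on the perturbation. We apply this scheme to a nonlinear iteration. The input on spectral radii is the following classical result.

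\begin{theorem}[\cite{BY}]\label{BY}
For every fixed $t\ge1$, almost surely, $\limsup_N\|W^t\|\le t+1$.
\end{theorem}

\subsection{Assumptions and results}
We work under the following assumptions.
\begin{itemize}
\item[\bf(X1)] The entries of the $N\times N$ matrix $W$ are independent with law $\mathcal N(0,1/N)$.
\item[\bf(A1)] The gain $g>1$ does not depend on $N$.
\end{itemize}
We endow $\R^N$ with $\langle x,y\rangle=N^{-1}\sum_ix_iy_i$ and with the associated norm $\|\cdot\|$. The quadratic Wasserstein distance is denoted by $\mathcal W_2$. An event holds \emph{with high probability} if its probability tends to $1$ as $N\to\infty$.

\begin{theorem}\label{main}
Assume {\bf(X1)} and {\bf(A1)}. The topological entropy of $f$ on $[-g,g]^N$ tends to $+\infty$ in probability.
\end{theorem}

This follows from a more precise statement.

\begin{theorem}\label{tree}
Assume {\bf(X1)} and {\bf(A1)}. Fix an integer $m\ge1$ and $\eps>0$. With high probability, there exist integers $n\ge1$ and $M\ge e^{(m\lambda-\eps)n}$, and points $x_\omega\in[-g,g]^N$ indexed by the sequences $\omega\in\{1,\dots,M\}^{\mathbb N}$, with the following properties.
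\begin{enumerate}
\item If $\omega$ and $\omega'$ first differ at position $i\ge1$, then $|\langle f^{in}(x_\omega),f^{in}(x_{\omega'})\rangle|\le\eps$.
\item For all $\omega$ and all $t\ge0$, we have $|\|f^t(x_\omega)\|^2-q|\le\eps$, and the empirical law of the coordinates of $Wf^t(x_\omega)$ is within $\eps$ of $\mathcal N(0,q)$ for $\mathcal W_2$.
\item For every $\omega$, there is an $m$-dimensional subspace such that, for each of its nonzero vectors $v$, all limit points of $t^{-1}\log\|Df^t(x_\omega)v\|$ lie in $[\lambda-\eps,\lambda+\eps]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For any fixed $R,\eps>0$, with high probability, $f$ has an ergodic invariant measure with entropy at least $R$ and at least $R$ positive Lyapunov exponents, supported on points which satisfy the second assertion of Theorem \ref{tree}.
\end{corollary}

Section \ref{rel} comments on these results. Section \ref{prel} gathers two lemmas on Gaussian matrices, and Section \ref{lin} linearizes one step of the dynamics. The absence of outliers is established in Section \ref{noout}, and the theorems in Section \ref{ren}.

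\section{Related results and remarks}\label{rel}
Theorem \ref{main} covers the whole range where chaos is predicted. For $g<1$ the origin is linearly stable, by Theorem \ref{BY}. The usual form $u\mapsto\tanh(gWu)$ of the model is conjugate to $f$ by $x=gu$.

Three questions are not settled here. We do not treat the continuous-time equation of \cite{SCS}. We do not show that the entropy is proportional to $N$, as the simulations of \cite{EWA} indicate. We make no claim on the orbit of a Lebesgue-typical point.

Several ingredients besides the scheme of \cite{BBCC} come from earlier work. Revealing a Gaussian matrix along an iteration is the conditioning technique of \cite{Bol,BM}. The use of many nearly orthogonal copies to beat a union bound is in the spirit of \cite{Sub}. The recursion for correlations is the classical mean-field one, see \cite{MSS,CDQS}; it was used in \cite{Poole} to follow curves through layers with independent weights. Cutting the image of a disc into pieces of bounded complexity is Yomdin's idea \cite{Yom}.

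\section{Gaussian matrices}\label{prel}
Set $\ell=\log N$. Throughout, $N$ is large and constants depend only on $g$ and $m$. We write $|\cdot|$ for the Euclidean norm in bounded dimension, $\|\cdot\|_{S_p}$ for Schatten norms, and $\one_S$ for the projection on the coordinates in $S$. A tuple $\bx$ of vectors of $\R^N$ is viewed as an array with $N$ rows, and $\|\bx\|^2$ is the sum of the squared norms of its columns. We denote by $\Gamma(\bx,\hat\bx)$ the matrix of scalar products between the columns of $\bx$ and those of $\hat\bx$. We freely use Gaussian concentration and isoperimetry \cite{Led}.

\subsection{Powers}
\begin{lemma}\label{powers}
Let $0<d_1<1$. There exist $\theta_0<1$, $\nu\in(0,1/4]$ and $C$, depending only on $d_1$, such that the following holds. Let $\delta\to0$, with $1/\delta$ bounded by a power of $\ell$. With high probability, $\|W\|\le3$ and, for all $t\ge1$ and all sets $S$ of cardinality at most $\delta N$,
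\begin{equation}\label{pw}
d_1^t\|W^t\|\le C\theta_0^t,\qquad d_1^t\|\one_SW^t\one_S\|\le C\delta^\nu\theta_0^t .
\end{equation}
\end{lemma}
\begin{proof}
Choose $\eta>0$ with $\theta_0=d_1(1+\eta)^2<1$. Theorem \ref{BY}, for one large $t$, and submultiplicativity give $\|W^t\|\le C(1+\eta)^t$ for all $t$. This proves the first bound. It also proves the second one for $t>t_0=\log(1/\delta)/(8\log6)$, as soon as $\nu\le\log(1+\eta)/(8\log6)$.

Let $t\le t_0$ and let $u,v$ be unit vectors. By orthogonal invariance, $\E\langle u,W^tv\rangle=\langle u,v\rangle N^{-1}\E\operatorname{Tr}W^t$. In Wick's expansion of the trace, each pairing yields a strongly connected directed graph with $t/2$ edges, hence with at most $t/2$ vertices. The expectation is therefore at most $t^t/N=N^{-1+o(1)}$ in modulus.

On $\{\|W\|\le3\}$, whose complement is exponentially unlikely, the function $\langle u,W^tv\rangle$ is $6^t$-Lipschitz for the Frobenius norm, and $6^t\le\delta^{-1/8}$. Concentration of a Lipschitz extension shows that
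$$\mathbb P\big(\|W\|\le3,\ |\langle u,W^tv\rangle|>\delta^{1/4}\big)\le2\exp(-cN\delta^{3/4}).$$
The union over all $S$ of $1/4$-nets of the unit spheres of $\R^S$ has at most $\exp(CN\delta\log(1/\delta))$ points. A union bound concludes the proof.
\end{proof}

\subsection{The matrix seen along a few orbits}
\begin{definition}
A subspace $\V\subset\R^N$ is \emph{$H$-split} if $W|_\V=G+\Delta$, where the linear maps $G,\Delta:\V\to\R^N$ satisfy:
\begin{itemize}
\item[\bf(S1)] $\|\Delta\|_{S_2}^2\le H$;
\item[\bf(S2)] for any tuple $\bx$ of four vectors in the unit ball of $\V$, the empirical law of the rows of $G\bx$ is within $N^{-1/5}$ of $\mathcal N(0,\Gamma(\bx,\bx))$ for $\mathcal W_2$.
\end{itemize}
\end{definition}

\begin{lemma}\label{split}
Let $H\ge1$ and let $p$ be bounded by a power of $\ell$. Consider a deterministic family of at most $e^{HN/4}$ lists of $p$ points. With high probability, for every list, the span of the vectors $f^t(x)$, with $x$ in the list and $0\le t\le\ell^3$, is $H$-split.
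\end{lemma}
\begin{proof}
Fix a list and apply the Gram--Schmidt procedure to these $p'$ vectors, in order of increasing time. When a vector depends on the preceding ones, choose measurably some new orthogonal direction. We get orthonormal vectors $e_1,\dots,e_{p'}$, where $e_a$ is a function of $We_1,\dots,We_{a-1}$. Hence $Z=(We_1,\dots,We_{p'})$ is a standard Gaussian $N\times p'$ matrix.

Let $\mathcal T$ be the closed set of matrices $Z^0$ such that, for every $p'\times4$ matrix $\alpha$ with columns in the unit ball, the empirical law of the rows of $Z^0\alpha$ is within $N^{-1/5}$ of $\mathcal N(0,\alpha^\top\alpha)$. For fixed $\alpha$ and $Z^0=Z$, the squared distance has mean $O(N^{-1/2}\ell)$ by \cite[Theorem 1]{FG}. The distance is $O(N^{-1/2})$-Lipschitz in $Z$, so it exceeds $N^{-1/5}/2$ with probability at most $e^{-cN^{3/5}}$. A $1/N$-net of the $\alpha$'s has $e^{O(p'\ell)}$ points. Thus $\mathbb P(Z\in\mathcal T)\ge1/2$.

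By isoperimetry, except with probability $e^{-HN/2}$, some $Z^0\in\mathcal T$ is within Frobenius distance $\sqrt{HN}$ of $Z$. Define $Ge_a$ as the $a$-th column of $Z^0$, and take a union bound over the lists.
\end{proof}

\section{Linearization of one step}\label{lin}
Let $\mathcal Q(Q)=\E\phi(\sqrt Q\xi)^2$. Since $0<y\phi'(y)<\phi(y)$ for $y>0$, the ratio $\mathcal Q(Q)/Q$ decreases strictly from $g^2$ to $0$. This justifies the definition of $q$, and shows that $\kappa=\mathcal Q'(q)\in(0,1)$.

If $Y,\tilde Y$ are centered jointly Gaussian variables with variance $q$ and correlation $r$, the Hermite expansion gives
$$q^{-1}\E\phi(Y)\phi(\tilde Y)=\mathcal C(r)=\sum_{i\text{ odd}}c^{(i)}r^i ,$$
where $c^{(i)}\ge0$, $\sum_ic^{(i)}=1$, $c^{(1)}=d^2$ and $\mathcal C'(1)=\chi$. As $\phi$ is not linear, $d<1<\chi$. The function $\mathcal R(r)=(1-\mathcal C(r))/(1-r)$ is Lipschitz and increases strictly from $1$ to $\chi$ on $[0,1]$. For $r<0$, it is at least $1/(1+|r|)$.

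To a \emph{pair} $(x,\tilde x)$ of distinct points, we associate
$$\rho=\|\tilde x-x\|,\qquad \bx=\Big(x,\frac{\tilde x-x}\rho\Big),\qquad r=1-\frac{\rho^2}{2q},$$
$$b=\frac{\|\tilde x\|^2-\|x\|^2}\rho,\qquad e=\big|\|x\|^2-q\big|+|b| .$$
The index $+$ refers to the pair $(f(x),f(\tilde x))$. With functions acting row by row,
\begin{equation}\label{step}
\bx_+=\Phi(W\bx)A,\qquad \Phi(y,v)=\Big(\phi(y),\ v\int_0^1\phi'(y+s\rho v)\,ds\Big),
\end{equation}
where $A=\operatorname{diag}(1,\rho/\rho_+)$.

The pair is \emph{$\eps$-Gaussian} if the empirical law of the rows of $W\bx$ is within $\eps$ of $\mathcal N(0,\Gamma(\bx,\bx))$ for $\mathcal W_2$. Two pairs are \emph{jointly $\eps$-Gaussian} if this holds for the four columns $(\bx,\hat\bx)$.

Assume that $r\ge-1/2$ and that $e$ is small. The matrix $\Gamma(\bx,\bx)$ has diagonal $(\|x\|^2,1)$ and off-diagonal entry $(b-\rho)/2$, so it is uniformly positive definite. Let $\bY$ be a centered Gaussian row vector with this covariance. We \emph{linearize} $\Phi$ by writing
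$$\Phi(\by)=\by B+\Psi(\by),\qquad B=\big(\E\,\partial_a\Phi_{a'}(\bY)\big)_{a,a'} .$$
With $D(Q)=\E\phi'(\sqrt Q\xi)$, the entries of $B$ are $D(\|x\|^2)$ and $D(\|\tilde x\|^2)$ on the diagonal, and $0$ and $(D(\|\tilde x\|^2)-D(\|x\|^2))/\rho$ off it. Hence $B=dI+O(e)$.

By oddness and integration by parts, $\Psi(\bY)$ is orthogonal to affine functions of $\bY$, and $\nabla\Psi(\bY)$ is centered. Consider a second such pair, marked with hats. Let $\Gamma=\Gamma(\bx,\hat\bx)$, and let $(\bY,\hat\bY)$ be Gaussian with cross-covariance $\Gamma$. Mehler's formula gives, entry by entry,
\begin{equation}\label{mehler}
\E\,\Psi(\bY)\otimes\hat\Psi(\hat\bY)=O(\|\Gamma\|^2),\qquad \E\,\nabla\Psi(\bY)\otimes\nabla\hat\Psi(\hat\bY)=O(\|\Gamma\|).
\end{equation}

We also record some elementary bounds, which are uniform in $\rho$. They follow by changing first $y$ and then $v$. For $\psi\in\{\Phi,\Psi,\nabla\Psi\}$,
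\begin{equation}\label{reg1}
|\psi(\by)|\le C(1+|\by|),\qquad|\psi(\by+\bh)-\psi(\by)|\le C|\bh|+C|\by|\min(|\bh|,1),
\end{equation}
and
\begin{equation}\label{reg2}
|\Psi(\by+\bh)-\Psi(\by)-\bh\nabla\Psi(\by)|\le C(1+|\by|)|\bh|^2 .
\end{equation}
By \eqref{reg1} and Cauchy--Schwarz, an $L^2$ perturbation of size $\eps\le1$ of a Gaussian vector $\bY$ changes $\psi(\bY)$ by $O(\sqrt\eps)$ in $L^2$. So a $\mathcal W_2$ error $\eps$ produces an error $O(\sqrt\eps)$ in all scalar products between such functions.

\begin{lemma}\label{one}
There exist $c_0\in(0,1/2]$, $c_1,c_2>0$ and $d_1,\theta_1<1$ with the following properties. Call a pair \emph{admissible} if $r\ge-c_0$ and $e\le c_1$, and let $\eps\le c_2$.
\begin{enumerate}
\item The image of an admissible $\eps$-Gaussian pair is admissible. Moreover $\rho_+\ge\rho/2$, $\|BA\|\le d_1$ and
\begin{gather}
\rho_+^2/\rho^2=\mathcal R(r)+O(e+\sqrt\eps),\qquad r_+=\mathcal C(r)+O(e+\sqrt\eps),\label{rho}\\
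e_+\le\theta_1e+O(\sqrt\eps).\label{defect}
\end{gather}
\item For two admissible and jointly $\eps$-Gaussian pairs,
\begin{align}
\|\Gamma_+\|&\le\theta_1\|\Gamma\|+O(\|\Gamma\|^2+\sqrt\eps),\label{cross1}\\
\|\Gamma_+\|&\le\theta_1\|\Gamma\|+O(|\Gamma_{11}|+e+\hat e+\rho+\hat\rho+\sqrt\eps).\label{cross2}
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $c_0$ with $(1+c_0)\max(d,\kappa)<1$. We have $\rho_+^2/\rho^2=\E\Phi_2(\bY)^2+O(\sqrt\eps)$. Replacing $\|x\|^2$ by $q$ and $b$ by $0$ in the covariance changes this expectation by $O(e)$ and turns it into $\mathcal R(r)$. This gives \eqref{rho}. For $c_1,c_2$ small, it follows that $\|A\|\le1+c_0$ and $\|BA\|\le d_1<1$. Since $\mathcal C(-c_0)>-c_0$, we also get $r_+\ge-c_0$.

Next, $\|x_+\|^2=\mathcal Q(\|x\|^2)+O(\sqrt\eps)$. Writing $\phi(y+\rho v)^2-\phi(y)^2=\rho\Phi_2(2\Phi_1+\rho\Phi_2)$, we find
$$\|\tilde x_+\|^2-\|x_+\|^2=\mathcal Q(\|\tilde x\|^2)-\mathcal Q(\|x\|^2)+O(\rho\sqrt\eps)=(\kappa+O(e))\rho b+O(\rho\sqrt\eps).$$
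This yields \eqref{defect}, and $e_+\le c_1$ if $c_2$ is small enough.

For two pairs, $\Gamma_+=A\,\E[\Phi(\bY)^\top\hat\Phi(\hat\bY)]\,\hat A+O(\sqrt\eps)$. By \eqref{mehler}, the expectation equals $B^\top\Gamma\hat B+O(\|\Gamma\|^2)$, whence \eqref{cross1}.

In the rest of the proof, $\approx$ denotes equality up to the error term of \eqref{cross2}. Write $\bY=(Y,V)$. We may replace $\Phi(\bY)$ by $(\phi(Y),V\phi'(Y))$, and we have $\E YV\approx0$; the same holds with hats. Integration by parts gives
\begin{align*}
\E\,\phi(Y)\hat V\phi'(\hat Y)&\approx\Gamma_{12}\,\E\phi'(Y)\phi'(\hat Y),\\
\E\,V\phi'(Y)\hat V\phi'(\hat Y)&\approx\Gamma_{22}\,\E\phi'(Y)\phi'(\hat Y)+\Gamma_{12}\Gamma_{21}\,\E\phi''(Y)\phi''(\hat Y).
\end{align*}
Now $\E\phi'(Y)\phi'(\hat Y)\approx d^2$, while $\E\phi(Y)\phi(\hat Y)\approx0\approx\E\phi''(Y)\phi''(\hat Y)$ by oddness. Hence $\Gamma_+\approx d^2A\Gamma\hat A$, which proves \eqref{cross2}.
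\end{proof}

\section{No outlier}\label{noout}
Let $d_1,\theta_1$ be given by Lemma \ref{one}, and then $\theta_0,\nu$ by Lemma \ref{powers}. Fix $\theta\in(\max(\theta_0,\theta_1),1)$. Set $H=\ell^{5m+6}$. Let $L$ be the integer part of a fixed power of $\ell$, so large that $\delta=H/L$ satisfies
\begin{equation}\label{choice}
H\delta^\nu\le1/\ell .
\end{equation}
Finally, set
$$k=L^{720},\qquad \Xi_t=\theta^tL^{-40}+k^{-1/4},\qquad \eps_t=L^8\,\Xi_t=\theta^tL^{-32}+L^{-172}.$$
All these parameters are bounded by powers of $\ell$, so any negative power of $N$ is negligible in comparison.

\begin{proposition}\label{stab}
Assume that $\|W\|\le3$ and that \eqref{pw} holds. Let $\V$ be $H$-split and let $n\le2\ell^2$. Consider $k$ admissible pairs, indexed by $j$, whose iterates up to time $n$ lie in $\V$. Denote the iterates by $\bx_t^j$, and assume that at time $0$
$$e^j\le L^{-80},\qquad\|\Gamma(\bx_0^j,\bx_0^{j'})\|\le L^{-80}\quad(j\ne j').$$
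Then, for more than $k/2$ indices $j$, we have $\|\Delta\bx_t^j\|\le\eps_t/4$ and $\rho_t^j\ge2^{-t}\rho_0^j$ for all $t\le n$.
\end{proposition}

\subsection{Ideas of the proof}
The perturbation $\Delta$ can act appreciably on a few directions only. It is therefore harmless for most $j$, unless the family $(\bx_t^j)_j$ develops an outlying singular value. By linearization, the family evolves under an operator close to $dW$, plus a remainder. The norm of $dW$ may be close to $2$, but its spectral radius is smaller than $1$. As in \cite{BBCC}, we expand in powers of this operator. The remainder is negligible except on a small set $S$ of coordinates, and the second bound of \eqref{pw} shows that what leaves $S$ hardly comes back to it.

\subsection{Proof of Proposition \ref{stab}}
A family $\bz=(\bz^j)_{j\in J}$ of $N\times2$ arrays is identified with the operator
$$\R^{2J}\to\R^N,\qquad (\alpha_j)\mapsto k^{-1/2}\sum_j\bz^j\alpha_j .$$
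With $\|\cdot\|_F$ the Frobenius norm, we thus have
$$\|\bz\|_{S_2}^2=k^{-1}\sum_j\|\bz^j\|^2,\qquad \|\bz\|_{S_4}^4=k^{-2}\sum_{j,j'}\|\Gamma(\bz^j,\bz^{j'})\|_F^2 .$$
Schatten norms decrease when $J$ is reduced.

Write $(\Delta u)_i=\langle\Delta_i,u\rangle$ with $\Delta_i\in\V$. By {\bf(S1)}, $N^{-1}\sum_i\|\Delta_i\|^2\le H$. So $S=\{i:\|\Delta_i\|^2>L\}$ has at most $\delta N$ elements. By {\bf(S2)} and Cauchy--Schwarz, $\|\one_SG\|\le C\delta^{1/4}$.

We construct sets $J_0=\{1,\dots,k\}\supset J_1\supset\cdots$. Let
$$a_t=\|\bx_t\|_{S_4},\qquad\sigma_t=\|\one_SW\bx_t\|_{S_4},$$
both computed on $J_t$. Our induction hypothesis is:
\begin{quote}
${\bf(I}_t{\bf)}$ the pairs indexed by $J_t$ are admissible at time $t$, the matrices $\Gamma_t^{jj'}=\Gamma(\bx_t^j,\bx_t^{j'})$ have norm at most $L^{-14}$ for distinct $j,j'\in J_t$, and $a_t\le L^7\Xi_t$.
\end{quote}
It holds for $t=0$, since $a_0\le CL^{-40}$. Assume that it holds up to time $t$.

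\medskip\noindent{\bf Step 1: Removal of a few indices.}
Set $\by^j=G\bx_t^j$ and $\bh^j=\Delta\bx_t^j$. We have $\|\bh\|_{S_2}\le\sqrt Ha_t$. Define
$$J_{t+1}=\{j\in J_t:\|\bh^j\|\le\ell^2\sqrt Ha_t\}.$$
At most $k\ell^{-4}$ indices are removed. Hence more than $k/2$ of them remain in $J_{n+1}$.

For $j\in J_{t+1}$, we have $\|\bh^j\|\le\eps_t/4$. By {\bf(S2)}, any two of these pairs are jointly $\eps_t$-Gaussian. As $\sqrt{\eps_t}\le2L^{-16}$, the first assertion of Lemma \ref{one} and \eqref{cross1} give the first two parts of ${\bf(I}_{t+1}{\bf)}$. They also give $\rho_{t+1}^j\ge\rho_t^j/2$ and $\|B_t^jA_t^j\|\le d_1$. It remains to bound $a_{t+1}$.

\medskip\noindent{\bf Step 2: Study of the remainder.}
We omit the index $t$. By \eqref{step},
\begin{equation}\label{linrec}
\bx_+^j=W\bx^jB^jA^j+\bn^j,\qquad\bn^j=\Psi^j(\by^j+\bh^j)A^j .
\end{equation}
We claim that, on $J_{t+1}$, we can write $\bn=\bn'+\bn''$ with $\bn''=\one_S\bn''$ and
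\begin{equation}\label{rem}
\|\bn'\|_{S_4}\le a/L+L^6k^{-1/4},\qquad\|\bn''\|_{S_4}\le2a/\ell+H\sigma+k^{-1/4}.
\end{equation}
Decompose
$$\Psi(\by+\bh)=\Psi(\by)+\bz+\bz'+\bz'',$$
where $\bz=\one_{S^c}\bh\nabla\Psi(\by)$, the term $\bz'$ is the Taylor remainder outside $S$, and $\bz''=\one_S(\Psi(\by+\bh)-\Psi(\by))$. We take $\bn''=\bz''A$, and we recall that $\|A^j\|\le2$.

Introduce $\beta^4=k^{-2}\sum_{j,j'\in J_t}\|\Gamma^{jj'}\|^4$. The diagonal terms and ${\bf(I}_t{\bf)}$ show that
\begin{equation}\label{beta}
a,\beta\ge ck^{-1/4},\qquad\beta\le Ck^{-1/4}+L^{-7}a .
\end{equation}
By {\bf(S2)}, the rows of $\by^j$ of length larger than $\ell$ contribute $O(N^{-1/5})$ to $\|\by^j\|$. Also, $|\bh_i^j|\le C\sqrt L$ for $i\notin S$. So in \eqref{reg1} and \eqref{reg2} we may replace $|\by|$ by $\ell$, at the cost of an error $O(N^{-1/6})$ in $S_2$ norm. By {\bf(S2)} again, the estimates \eqref{mehler} hold for the empirical averages, up to $O(N^{-1/10})$. All these errors are absorbed thanks to \eqref{beta}. We now bound the four terms.

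\emph{First term.} By \eqref{mehler}, $\|\Psi(\by)\|_{S_4}\le C\beta$.

\emph{Second term.} Let $(\alpha_j)$ be a unit vector. For $i\notin S$, the $i$-th coordinate of $k^{-1/2}\sum_j\bz^j\alpha_j$ is $\langle\Delta_i,\zeta_i\rangle$, where
$$\zeta_i=k^{-1/2}\sum_j\bx^j\,\nabla\Psi^j(\by_i^j)\,\alpha_j\in\V .$$
By \eqref{mehler},
$$\frac1N\sum_{i=1}^N\|\zeta_i\|^2\le\frac Ck\sum_{j,j'}|\alpha_j||\alpha_{j'}|\big(\|\Gamma^{jj'}\|^2+N^{-1/10}\big)\le C\beta^2 .$$
Hence $\|\bz\|_{S_\infty}\le C\sqrt L\beta$. Since $\|\bz\|_{S_2}\le C\ell\sqrt Ha$, interpolation gives $\|\bz\|_{S_4}\le C(\ell\sqrt{HL}\,a\beta)^{1/2}$.

\emph{Third term.} Consider the tensor squares of the columns of the $\bx^j$. Their Gram matrix, divided by $k$, has Frobenius norm $O(\beta^2)$. Testing on $\Delta_i\otimes\Delta_i$, we get $k^{-1}\sum_j|\bh_i^j|^4\le CL^2\beta^2$ for $i\notin S$. By \eqref{reg2}, $\|\bz'\|_{S_4}\le\|\bz'\|_{S_2}\le C\ell L\beta$.

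These three bounds give
$$\|\bn'\|_{S_4}\le L^2(\beta+\sqrt{a\beta})\le a/(2L)+L^5\beta .$$
With \eqref{beta}, this is the first half of \eqref{rem}.

\emph{Fourth term.} By H\"older's inequality, $\|\one_S\bh\|_{S_{4/3}}\le\|\Delta\|_{S_2}\|\bx\|_{S_4}\le\sqrt Ha$. Since $\bh=W\bx-G\bx$, we also have $\|\one_S\bh\|_{S_4}\le\sigma+C\delta^{1/4}a$. Interpolating and using \eqref{reg1},
$$\|\bn''\|_{S_4}\le C\ell\|\one_S\bh\|_{S_2}+k^{-1/4}\le C\ell H^{1/4}\sqrt{a(\sigma+\delta^{1/4}a)}+k^{-1/4}.$$
This is at most $a/\ell+H(\sigma+\delta^{1/4}a)+k^{-1/4}$. By \eqref{choice}, the second half of \eqref{rem} follows.

\medskip\noindent{\bf Step 3: Iterated expansion.}
For $u\le t+1$, iterating \eqref{linrec} on $J_u$ gives
$$\bx_u=W^u\bx_0\Pi_{0,u}+\sum_{s<u}W^{u-1-s}\,\bn_s\,\Pi_{s+1,u},$$
where $\Pi_{s,u}$ is block diagonal in $j$ and $\|\Pi_{s,u}\|\le d_1^{u-s}$. We apply \eqref{pw} to this identity, and to its product by $\one_SW$:
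\begin{align*}
a_u&\le C\theta_0^ua_0+C\sum_{s<u}\theta_0^{u-s}\big(\|\bn'_s\|_{S_4}+\|\bn''_s\|_{S_4}\big),\\
\sigma_u&\le C\theta_0^ua_0+C\sum_{s<u}\theta_0^{u-s}\big(\|\bn'_s\|_{S_4}+\delta^\nu\|\bn''_s\|_{S_4}\big).
\end{align*}

\medskip\noindent{\bf Step 4: Conclusion.}
Let $\bar a$ and $\bar\sigma$ be the maxima of $a_u/\Xi_u$ and $\sigma_u/\Xi_u$ over $u\le t+1$. Since $\theta>\theta_0$, we have $\sum_{s<u}\theta_0^{u-s}\Xi_s\le C\Xi_u$. So \eqref{rem} yields
$$\bar a\le C\big(L^6+\bar a/\ell+H\bar\sigma\big),\qquad\bar\sigma\le C\big(L^6+\bar a/L+\delta^\nu(\bar a+H\bar\sigma)\big).$$
By \eqref{choice}, the second inequality implies $H\bar\sigma\le C(HL^6+\bar a/\ell)$. The first one then gives $\bar a\le CHL^6\le L^7$. This proves ${\bf(I}_{t+1}{\bf)}$. The indices of $J_{n+1}$ have the required properties.\qed

\section{Renewal; proof of Theorem \ref{tree}}\label{ren}
We keep the parameters of Section \ref{noout} and set
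$$\tau=e^{-\ell^{3/2}},\qquad T_1=\lceil\ell^2\rceil,\qquad T_2=\lceil K\ell\rceil,\qquad n=T_1+T_2,$$
where $K\ge2/\lambda$ is a large constant chosen in Step 2. Let $\I=[-1,1]^m$, and let $\D(s,\varrho)\subset\mathbb C^m$ be the closed polydisc with center $s$ and radius $\varrho$. All holomorphic maps below are real at real points.

A \emph{chart} is a holomorphic map $\gamma:\D(0,2)\to\mathbb C^N$ with $\|\gamma\|\le g+1$. A \emph{patch} is a holomorphic map $\pi:\D(0,2)\to\mathbb C^N$ such that
$$\|\pi(z)-p-\tau Ez\|\le\tau^{3/2}$$
for some $p\in\R^N$ and some linear isometry $E:\R^m\to\R^N$.

\begin{definition}
A \emph{bundle} is a family of $k$ patches $\pi_j$, with data $(p_j,E_j)$, such that
\begin{itemize}
\item[\bf(B1)] the quantities $\|p_j\|^2-q$ and $\langle p_j,E_jv\rangle$ are at most $L^{-81}$ in modulus, for all unit vectors $v$;
\item[\bf(B2)] the entries of $\Gamma((p_j,E_jv),(p_{j'},E_{j'}v'))$ are at most $L^{-81}$ in modulus, for $j\ne j'$ and all unit vectors $v,v'$.
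\end{itemize}
We fix a deterministic \emph{initial} bundle $\pi_j(z)=p_j+\tau E_jz$, in which the vectors $p_j/\sqrt q$ and the columns of the $E_j$ are orthonormal. A bundle is \emph{simple} if it is the initial one, or if all the sets $\pi_j(\I)$ are contained in $f^{T_2}(\gamma(\I))$ for a single chart $\gamma$.

A \emph{test pair} of a patch $\pi$ is a pair $(\pi(s),\pi(s'))$ with $s,s'\in\I$ and $|s-s'|\ge e^{-\ell^3}$. The patch is \emph{regular} if the $t$-th iterates of any two of its test pairs are jointly $\eps_t$-Gaussian, for all $t\le n$.
\end{definition}

The point of this definition is that a chart, which may depend on $W$, can be described with $O(HN)$ bits, whereas a bundle has $k\gg H$ nearly orthogonal members. We show that a simple bundle contains a regular patch, and that a regular patch produces many simple bundles.

By Cauchy's estimate, $D\pi=\tau E+O(\tau^{3/2})$ on $\D(0,1)$. So a test pair satisfies $\rho=(1+o(1))\tau|s-s'|$, and its array $\bx$ is within $O(\tau^{1/2})$ of $(p,Ev)$ for some unit vector $v$.

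\medskip\noindent{\bf Step 1: Existence of regular patches.}

\begin{proposition}\label{regular}
With high probability, $\|W\|\le3$ and every simple bundle contains a regular patch.
\end{proposition}
\begin{proof}
The Taylor coefficient of multi-index $\alpha$ of a chart has norm at most $(g+1)2^{-\sum_a\alpha_a}$. Truncate the series at degree $\ell^5$ in each variable, and round each coefficient with precision $e^{-\ell^5}$. This leaves $\exp(O(N\ell^{5m+5}))$ possibilities. Round also $4k$ parameters in $\I$ with the same precision. We obtain a deterministic family of at most $e^{HN/4}$ lists, such that any $4k$ points of any set $\gamma(\I)$ are within $e^{-\ell^4}$ of a list. We may assume that the same is true for any $4k$ real points of the initial bundle. We work on the event where the conclusions of Lemma \ref{powers} and of Lemma \ref{split}, for this family, hold.

Suppose that a simple bundle has no regular patch. For each $j$, choose two test pairs of $\pi_j$ which violate regularity. Approximate the $4k$ corresponding points of $\gamma(\I)$, or of the initial bundle, by a list. Since $f$ is $3g$-Lipschitz, the true and approximate orbits stay within $e^{-\ell^4/2}$ of each other for $T_2+n$ steps. The approximate orbits lie in an $H$-split space.

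By {\bf(B1)} and {\bf(B2)}, Proposition \ref{stab} applies to the $k$ approximate first pairs. It also applies to the $k$ approximate second pairs, with the same $G$ and $\Delta$. Some index $j$ satisfies both conclusions. By {\bf(S2)}, its two approximate pairs are jointly $\eps_t/2$-Gaussian at each time $t\le n$.

Their distances $\rho_t$ remain larger than $e^{-2\ell^3}$. So their arrays $\bx_t$ are within $e^{-\ell^4/3}$ of those of the true pairs. The true pairs are then jointly $\eps_t$-Gaussian, which is a contradiction.
\end{proof}

From now on, $W$ is a fixed matrix satisfying the conclusion of Proposition \ref{regular}, and $\pi$ is a regular patch of a bundle.

\medskip\noindent{\bf Step 2: Expansion and decorrelation.}
By Lemma \ref{one}, the iterates of a test pair are admissible up to time $n$, and
\begin{equation}\label{errors}
e_t+\sqrt{\eps_t}\le CL^{-16}\quad(t\le n),\qquad e_t+\sqrt{\eps_t}\le CL^{-86}\quad(2\ell\le t\le n).
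\end{equation}
By \eqref{rho}, $\log(\rho_{t+1}/\rho_t)=\lambda+O(\rho_t^2+L^{-16})$. Thus $\rho_t=(1+o(1))e^{\lambda t}\rho_0$, as long as the preceding distances are at most $\ell^{-2}$.

The second derivatives of $f^t\circ\pi$ on $\I$ are bounded by $e^{C\ell^2}$ for $t\le n$. Using the test pair with parameters $s$ and $s+e^{-\ell^3}v$, where $|v|=1$, we deduce that
\begin{equation}\label{growth}
\|D(f^t\circ\pi)(s)v\|=(1+o(1))\,\tau e^{\lambda t},\qquad s\in\tfrac34\I,\quad t\le n .
\end{equation}
Moreover, the direction of this derivative is within $e^{-\ell^2}$ of the second column of $\bx_t$. We call such a pair a \emph{tangent pair} at $s$.

Set $\varrho=N^{-1}\tau^{-1}e^{-\lambda T_1}$, and consider a test pair with $|s-s'|\ge\varrho/(2k)$. Its distance reaches $N^{-2}$ by time $T_1$. By \eqref{rho}, the distance is multiplied by at least $1+c$ at each step while $r\ge1/2$. Once $r\le1/2$, this inequality persists, and $|r_+|\le(1-c)|r|+O(e+\sqrt\eps)$. Since the scalar product of the two points is $qr+O(e)$, we conclude from \eqref{errors} that, if $K$ is large enough,
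\begin{equation}\label{decor}
|\langle f^t\pi(s),f^t\pi(s')\rangle|\le CL^{-86},\qquad T_1+T_2/2\le t\le n .
\end{equation}

\medskip\noindent{\bf Step 3: Construction of charts.}

\begin{lemma}\label{chart}
For $s_0\in\frac12\I$, the map $\gamma(z)=f^{T_1}\pi(s_0+\varrho z)$ extends to a chart.
\end{lemma}
\begin{proof}
Let $\varrho_t=2\varrho\,e^{\lambda(T_1-t)/2}$, and note that $\varrho_0=o(1)$. We show by induction on $t\le T_1$ that $f^t\circ\pi$ is holomorphic on $\D(s_0,\varrho_t)$, with partial derivatives bounded by $\Lambda\tau e^{\lambda t}$, for some constant $\Lambda\ge2$. This is true for $t=0$.

If it holds at time $t$, then $f^t\pi(z)$ is within $2m\Lambda/N$ of the real vector $f^t\pi(s_0)$. So the coordinates of $Wf^t\pi(z)$ have imaginary part at most $6m\Lambda/\sqrt N\le1$. In this strip, $\phi$ is holomorphic and $\phi'$ is bounded. Hence $f^{t+1}\circ\pi$ is holomorphic on $\D(s_0,\varrho_t)$, with partial derivatives bounded by $C_1\Lambda\tau e^{\lambda(t+1)}$, where $C_1\ge1$ depends only on $g$. At real points, \eqref{growth} gives the better bound $2\tau e^{\lambda(t+1)}$.

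We apply the two-constants theorem in each variable successively. Since $\varrho_{t+1}/\varrho_t=e^{-\lambda/2}$, there is $\vartheta<1$, depending only on $\lambda$ and $m$, such that the partial derivatives are bounded on $\D(s_0,\varrho_{t+1})$ by
$$(C_1\Lambda)^\vartheta\,2^{1-\vartheta}\,\tau e^{\lambda(t+1)}.$$
For $\Lambda$ large, this closes the induction. At time $T_1$, we get $\|\gamma\|\le g+2m\Lambda/N$ on $\D(0,2)$.
\end{proof}

\medskip\noindent{\bf Step 4: Construction of bundles.}

\begin{lemma}\label{renew}
For $s_0\in\frac12\I$, there are invertible affine maps $\psi_1,\dots,\psi_k$, which send $\I$ into $s_0+\varrho\I$, such that the maps $f^n\circ\pi\circ\psi_j$ form a simple bundle.
\end{lemma}
\begin{proof}
Let $\gamma$ be the chart of Lemma \ref{chart}, and let $z_j=(j/(2k),0,\dots,0)$. By \eqref{growth}, the singular values of $D(f^{T_2}\circ\gamma)(z_j)$ are $(1+o(1))N^{-1}e^{\lambda T_2}\ge1$. Write its polar decomposition as $E_jP_j$, with $E_j$ an isometry and $\|P_j^{-1}\|\le1$. Set
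$$p_j=f^{T_2}\gamma(z_j),\qquad\psi_j(z)=s_0+\varrho(z_j+\tau P_j^{-1}z).$$

The crude bound on $\phi'$ in the strip shows that $f^{T_2}\circ\gamma$ is holomorphic and bounded by $g+1$ on $\D(z_j,e^{-C\ell})$. Therefore, on $\D(0,2)$,
$$\|f^n\pi\psi_j(z)-p_j-\tau E_jz\|\le C\tau^2e^{2C\ell}\le\tau^{3/2}.$$
We thus have $k$ patches, and they send $\I$ into $f^{T_2}(\gamma(\I))$.

Property {\bf(B1)} follows from \eqref{errors} at time $n$, applied to the tangent pairs at $s_0+\varrho z_j$. For {\bf(B2)}, take tangent pairs at $s_0+\varrho z_j$ and at $s_0+\varrho z_{j'}$, in arbitrary directions. Between the times $T_1+T_2/2$ and $n$, the error term of \eqref{cross2} is $O(L^{-86})$, by \eqref{errors} and \eqref{decor}. Iterating \eqref{cross2}, we get $\|\Gamma_n\|\le C\theta_1^{T_2/2}+CL^{-86}$, which is much smaller than $L^{-81}$.
\end{proof}

\medskip\noindent{\bf Step 5: Conclusion.}
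Enumerate the boxes $s_0+\varrho\I$, for $s_0\in10\varrho\mathbb Z^m\cap\frac12\I$, as $\mathcal B_1,\dots,\mathcal B_M$. We have
$$\log M=m\log(1/\varrho)+O(1)=(m\lambda-o(1))n .$$
By Lemma \ref{renew} and Proposition \ref{regular}, for each regular patch $\pi$ of a bundle and each $a\le M$, there is an invertible affine map $\psi$ with $\psi(\I)\subset\mathcal B_a$ such that $f^n\circ\pi\circ\psi$ is again a regular patch of a bundle.

Start from a regular patch of the initial bundle and apply this operation once. We get a patch $\pi_\emptyset$ with $\pi_\emptyset(\I)\subset[-g,g]^N$. Define recursively
$$\pi_{\omega_1\dots\omega_i}=f^n\circ\pi_{\omega_1\dots\omega_{i-1}}\circ\psi_{\omega_1\dots\omega_i},\qquad\psi_{\omega_1\dots\omega_i}(\I)\subset\mathcal B_{\omega_i}.$$
For an infinite sequence $\omega$, the compact sets $\psi_{\omega_1}\circ\dots\circ\psi_{\omega_1\dots\omega_i}(\I)$ are nested. Choose $s_\omega$ in their intersection and set $x_\omega=\pi_\emptyset(s_\omega)$.

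For every $i$, the point $f^{in}(x_\omega)$ belongs to $\pi_{\omega_1\dots\omega_i}(\mathcal B_{\omega_{i+1}})$. Moreover, $Df^{in}(x_\omega)$ maps the range of $D\pi_\emptyset(s_\omega)$ onto the tangent space of that patch. The first assertion of Theorem \ref{tree} now follows from \eqref{decor}, since distinct boxes are at distance at least $8\varrho$. The second one follows from regularity and \eqref{errors}, and the third one from \eqref{growth}.\qed

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
We may assume that $\eps\le q/4$. Let $\Omega$ be the set of points of $[-g,g]^N$ which satisfy the second assertion of Theorem \ref{tree}. It is compact, $f(\Omega)\subset\Omega$, and it contains all the $x_\omega$.

If $\omega$ and $\omega'$ first differ at position $i$, then
$$\|f^{in}(x_\omega)-f^{in}(x_{\omega'})\|^2\ge2q-4\eps\ge q .$$
So, for every $D$, the set $\Omega$ contains $M^D$ orbits which are $\sqrt q$-separated on the time interval $[0,Dn]$. The entropy of $f$ on $\Omega$ is therefore at least $m\lambda-\eps$. As $m$ is arbitrary, Theorem \ref{main} follows.

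The variational principle provides an ergodic measure on $\Omega$ with entropy at least $m\lambda-2\eps$. By Ruelle's inequality \cite{Rue}, this entropy is at most the sum of the positive Lyapunov exponents, each of which is at most $\log(3g)$. Taking $m$ large proves Corollary \ref{cor}.
\end{proof}

\end{document}
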